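\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\gl{\mathfrak{gl}}
\def\gsl{\mathfrak{sl}}
\def\gr{\operatorname{gr}}
\def\pr{\operatorname{pr}}
\def\ev{\operatorname{ev}}
\def\half{\tfrac12}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}
\pagestyle{plain}

\title{Bethe ansatz for the local integrals of motion of $\cW_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The principal $\cW$-algebra of $\gsl_N$ carries a commuting family of local integrals of motion, which for $N=2$ are the quantum KdV Hamiltonians. Litvinov conjectured that their spectrum is governed by the Bethe equations of the affine Yangian of $\gl_1$, and Proch\'azka and Watanabe extended this conjecture to the two-parameter algebra $\cW_\infty$. In this paper, we construct the local integrals of motion of $\cW_\infty$ and study them on an arbitrary simple module with rational highest weight. We prove that every joint eigenvalue comes from a solution of the Bethe equations in polynomial form, and that every admissible solution gives a joint eigenvalue. For generic Verma modules over $\cW(\gsl_N)$ with $N\geq 3$, the spectrum is simple and is in bijection with the admissible solutions.
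\end{abstract}

\maketitle

\section{Introduction}
For $N\geq 2$, Feigin and Frenkel \cite{FF} showed that the principal $\cW$-algebra $\cW(\gsl_N)$ at generic level contains a field of weight $s+1$ for each $s\geq1$ not divisible by $N$, such that the zero modes $I_s$ of these fields commute. The operators $I_s$ are called \emph{local integrals of motion}. They preserve the graded pieces of any highest weight module, and the problem of diagonalizing them goes back to Bazhanov, Lukyanov and Zamolodchikov \cite{BLZI}. The construction of $I_s$ is cohomological and gives no direct access to the eigenvalues.

A conjecture of Litvinov \cite{Lit}, which is related to ideas of Nekrasov and Okounkov, asserts that the eigenvectors of degree $n$ are labelled by solutions of the \emph{Bethe equations}
\begin{equation}\label{bethe}
\psi(x_j)\prod_{k\neq j}\varphi(x_j-x_k)=1,\quad 1\le j\le n,\qquad \varphi(x)=\prod_{a=1}^3\frac{x-h_a}{x+h_a},
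\end{equation}
and that the eigenvalues are symmetric polynomials in $x_1,\dots,x_n$. Here $h_1+h_2+h_3=0$, the $h_a$ encode the central charge, and the rational function $\psi$ encodes the highest weight. The conjecture was extended to cosets in \cite{AL}, and to the two-parameter algebra $\cW_\infty$ by Proch\'azka and Watanabe \cite{PW}.

More generally, the right side of \eqref{bethe} can be replaced with a twist parameter $\tau$. For $\tau\ne1$ the equations describe a nonlocal system, the intermediate long wave hierarchy. For generic $\tau$, Feigin, Jimbo and Mukhin \cite{FJM} proved Litvinov's conjecture for this system, using the Bethe ansatz for quantum toroidal $\gl_1$ \cite{FJMMI,FJMMII}; see also \cite{AO,LV}. The local case $\tau=1$ is singular: the nonlocal Hamiltonians have poles there, and some of the roots escape to infinity. To our knowledge, in this case the conjecture has only been tested for the first few $I_s$, and completeness of the Bethe ansatz has not been proven. A different description of the spectrum, by differential operators, was proposed in \cite{BLZII}. It has recently been compared with the first few $I_s$ in \cite{KP}, and with the first three at $c=-2$ in \cite{MR}. We do not use it.

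\subsection{Local integrals of motion of $\cW_\infty$}
Fix $\theta\in\C\setminus\{0,1\}$, and set
$$(h_1,h_2,h_3)=(-\theta,\ \theta-1,\ 1),\qquad \kappa=\theta(\theta-1).$$
The algebra $\cW=\cW_\infty$ depends on $\kappa$ and on a rank parameter $\nu\neq0$, and it maps onto $\cW(\gsl_N)$ when $\nu=N$. We show in Theorem \ref{thm:IM} that it has commuting local integrals $I_s$ for all $s\ge1$, which specialize to those of \cite{FF}.

The simple highest weight $\cW$-modules $L(\psi)=\bigoplus_n L(\psi)_n$ are labelled by series $\psi(u)$ with $\log\psi=\nu u^{-1}+O(u^{-3})$. Let $E_s(\psi)$ be the eigenvalue of $I_s$ on the highest weight vector. For $Q(u)=\prod_{j=1}^n(u-x_j)$, set
\begin{equation}\label{dress}
\psi_Q(u)=\psi(u)\prod_{j=1}^n\varphi(u-x_j).
\end{equation}
Then $E_s(\psi_Q)$ is a symmetric polynomial in the $x_j$. We call $x=(x_1,\dots,x_n)$ \emph{nonresonant} if $x_i-x_j\notin\{0,h_1,h_2,h_3\}$ for all $i\ne j$. A solution of \eqref{bethe} is \emph{admissible} if it is nonresonant and avoids the zeros and poles of $\psi$. Solutions are counted up to permutation.

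Suppose that $\psi=A/B$, with $A,B$ monic polynomials. Our main result consists of the following statements; see Corollary \ref{cor:admissible} and Theorems \ref{thm:complete} and \ref{thm:Q}.
\begin{enumerate}
\item Every joint eigenvalue of the $I_s$ on $L(\psi)_n$ equals $(E_s(\psi_Q))_{s\geq1}$ for a unique monic $Q$ of degree $n$, and
\begin{equation}\label{baxter}
Q(u)\quad\text{divides}\quad A(u)\prod_{a=1}^3Q(u-h_a)+B(u)\prod_{a=1}^3Q(u+h_a).
\end{equation}
This is \eqref{bethe} with denominators cleared.
\item For every admissible solution of \eqref{bethe}, $(E_s(\psi_Q))_{s\geq1}$ is a joint eigenvalue on $L(\psi)_n$.
\item Let $N\geq3$. For generic Verma modules over $\cW(\gsl_N)$, and also for generic $\theta$ and generic $\psi$ with $N$ poles, the joint spectrum is simple and is in bijection with the admissible solutions.
\end{enumerate}

The method is adapted from the work of Creutzig, Kovalchuk and Linshaw on generalized parafermions \cite{CKL}. They determine an unknown rational function, attached to a universal $\cW_\infty$-algebra, from infinitely many coincidences with principal $\cW$-algebras of growing rank. They then specialize it to points where the original argument does not apply. Here the unknown function is the eigenvalue of $I_s$ on a Bethe functional. The coincidences occur at reducible modules of $\cW(\gsl_N)$ for large $N$, where this eigenvalue is that of another highest weight vector. No formula for $I_s$ with $s>2$ is needed.

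Two other ideas are borrowed. Feigin, Jimbo, Miwa and Mukhin \cite{FJMMI} observed that the Bethe equations make evaluation into a trace on a bimodule over a shuffle algebra. The relation between products of Miura operators and Calogero systems is taken from \cite{GR,GRZ}. We also note that \eqref{dress} has the same shape as the substitution rule for transfer matrices in \cite{FH,FJMMII}.

\subsection{Applications}
Statement (3) proves Litvinov's conjecture for the local integrals of $\cW(\gsl_N)$ for all $N\geq3$, including completeness. Statements (1) and (2) have no genericity hypothesis. They apply to every simple highest weight module of $\cW(\gsl_N)$ with $N\ge2$ and $c\neq N-1$, including the minimal models. They also apply to the Gaiotto--Rap\v{c}\'ak $Y$-algebras, such as the generalized parafermion algebras of type $A$, whose free field modules have rational $\psi$ \cite{PR}.

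For the Virasoro algebra we obtain (1) and (2), but not (3). That is, we do not prove that for generic parameters all the polynomials $Q$ in (1) are admissible. The obstruction is described at the end of the paper.

\section{Vertex algebras}
Let $\pi_N$ be the Heisenberg vertex algebra with generators $J_1,\dots,J_N$ satisfying $J_a(y)J_b(w)\sim\kappa\,\delta_{ab}(y-w)^{-2}$. We write $a'=\partial a$. The coefficients $U_1,\dots,U_N$ of the Miura operator
$$\Lambda=(\partial+J_1)\cdots(\partial+J_N)=\sum_{k\geq0}U_k\partial^{N-k}$$
freely generate the algebra $\cW(\gl_N)$ \cite{AM}. Its structure constants are polynomial in $N$, in the following sense.

\begin{thm}[\cite{Pr,GRZ}; see also \cite{Lin}]\label{thm:universal}
There is a vertex algebra $\cV=\cV_\nu$ over $\C[\kappa^{\pm1},\nu]$, freely generated by fields $U_k$ of weight $k\geq1$, whose specialization at any integer $\nu=N\geq0$ maps onto $\cW(\gl_N)$. The map sends $U_k$ to $U_k$ for $k\le N$, and to zero for $k>N$.
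\end{thm}

This map is bijective in weights at most $N$, so identities in $\cV$ can be checked in $\pi_N$ for large $N$. For example, setting $J=U_1$, we see that $J_{(k)}U_b$ is a multiple of $U_{b-k}$, and that $J_{(1)}U_b=\kappa(\nu-b+1)U_{b-1}$.

From now on $\nu\ne0$. Then $J$ generates a Heisenberg algebra $\cH$, and $\cV=\cH\otimes\cW$, where $\cW$ is the commutant of $\cH$. Let $\pr:\cV\to\cW$ be the projection which kills the positive weight part of $\cH$. The fields $\tilde U_k=\pr U_k$ for $k\geq2$ freely generate $\cW$. Its Virasoro field is $-\tilde U_2/\kappa$, with central charge $c=(\nu-1)(1-\nu(\nu+1)/\kappa)$.

We write modules in the cylinder coordinate \cite{Z}, so that $a(y)=\sum_k a_ke^{-ky}$. Then $(a')_k=-ka_k$ and $[a_0,b_k]=(a_{(0)}b)_k$, and
\begin{equation}\label{modes}
(\no{ab})_k=\sum_{l>0}a_{-l}b_{k+l}+\sum_{l\geq0}b_{k-l}a_l+\sum_{j\geq0}c_j\,(a_{(j)}b)_k
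\end{equation}
for universal constants $c_j$. When it acts on a module, $J_k$ denotes a mode of $J$; the modes of the individual bosons are written $J_{a,k}$.

A highest weight is a series $P(u)=u^\nu(1+P_1u^{-1}+\cdots)$, where $P_k$ is the eigenvalue of $U_{k,0}$ on a vector killed by all positive modes. The Fock module $F(p)$ of $\pi_N$, on which $J_{a,0}=p_a$, has $P=\prod_a(u+p_a)$. For generic $p$ it is the Verma module of $\cW(\gl_N)$, and Verma modules have PBW bases \cite{Ar,SV}. Translating $u$ changes only the eigenvalue of $J_0$, so unless stated otherwise we assume $P_1=0$. We set
$$\psi(u)=P(u+\half)/P(u-\half).$$
The coefficients of $P$ and $\psi$ determine each other polynomially, and $\psi_Q$ corresponds to
\begin{equation}\label{PQ}
P_Q(u)=P(u)\prod_{j=1}^n\Big(1-\frac{\kappa}{(u-x_j)^2-\frac14}\Big).
\end{equation}

Let $\cO=\C[\theta,\kappa^{-1},\nu^{\pm1},P_2,P_3,\dots]$, and let $M=\bigoplus_nM_n$ be the universal $\cV$-module over $\cO$ generated by a vector $v_P$ of highest weight $P$. It is spanned by monomials in the modes $U_{k,-r}$, $r>0$, applied to $v_P$. Its specializations are denoted by $M(P)$. A \emph{Fock point} is a specialization at which $\nu=N$ is a positive integer and $P$ is a polynomial. At such a point we have a map $M(P)\to F(p)$.

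\begin{lemma}\label{lem:dense}
For fixed $n$ and $K$, the tuples
$$(\theta,\ \nu,\ P_2,\dots,P_K,\ x_1,\dots,x_n,\ \psi(x_1),\dots,\psi(x_n))$$
coming from Fock points are Zariski dense in affine space.
\end{lemma}
\begin{proof}
For generic $x$ and any $N\geq K+2n$, we can prescribe $P_2,\dots,P_K$ together with the $2n$ values $P(x_j\pm\half)$.
\end{proof}

In particular $M_0\cong\cO$. For a module $X$, let $X^\circ$ be the joint kernel of the $J_k$ with $k>0$. It is a $\cW$-module, and $X=X^\circ\oplus\sum_{k>0}J_{-k}X$. The \emph{radical} of $M(P)$ is its maximal proper graded submodule, and $L(\psi)=(M(P)/\text{radical})^\circ$.

A vector lies in the radical exactly when all elements of $M_0$ obtained from it by applying modes vanish. Therefore, for $v\in M$, lying in the radical is a Zariski closed condition on the parameters. The same is true of an upper bound on $\dim L(\psi)_n$.

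\begin{lemma}\label{lem:dim}
The dimension of $L(\psi)_n$ is at most the coefficient $d_n$ of $z^n$ in $\prod_{r\geq1}(1-z^r)^{-N_r}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $P$ is a polynomial of degree $N$, and $N_r=N-1$;
\item[(b)] $\psi=A/B$ with $A,B$ monic of degree $N$, and $N_r=rN-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), $L(\psi)$ is a quotient of a Verma module of $\cW(\gsl_N)$.

In case (b), write $\psi=\prod_i(u-a_i)/(u-b_i)$. Since the bound is a closed condition, we may assume that each $m_i=b_i-a_i$ is a positive integer. Then $P$ is the product over $i$ of the polynomials with roots $a_i+\frac12,a_i+\frac32,\dots,b_i-\frac12$. Up to translation, the $i$th factor is the highest weight of the vacuum module of $\cW(\gl_{m_i})$. Factoring $\Lambda$, we see that $L(\psi)$ is a subquotient of $X^\circ$, where $X$ is the tensor product of these $N$ modules. Each of them is a Heisenberg Fock module tensored with a space whose character is at most $\prod_r(1-z^r)^{1-r}$. Passing to $X^\circ$ removes one Heisenberg factor, and the bound follows.
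\end{proof}

Let $H=U_3-\no{U_1U_2}+\frac13\no{U_1^3}$, and let $\delta=\kappa^{-1}H_{(0)}$, which is a derivation of $\cV$. Expanding $\Lambda$ shows that in $\pi_N$,
\begin{equation}\label{Hfree}
H\equiv\tfrac13\sum_a\no{J_a^3}-\sum_{a<b}J_aJ_b'\pmod{\partial\pi_N}.
\end{equation}
It follows that $H_0v_P=P_3v_P$.

\begin{lemma}\label{lem:lax}
In $\cV$, with $\Lambda=\sum_kU_k\partial^{\nu-k}$, we have $\delta\Lambda=-[\partial^2,\Lambda]+\no{J'\Lambda+\Lambda J'}$.
\end{lemma}
\begin{proof}
By \eqref{Hfree}, $\delta J_a=2\no{J_aJ_a'}+\sum_{b<a}J_b''-\sum_{b>a}J_b''$. This equals $\no{D_{a-1}(\partial+J_a)-(\partial+J_a)D_a}$, where $D_a=-\partial^2-\sum_{b\leq a}J_b'+\sum_{b>a}J_b'$. Each $J_a$ occurs at most once in a monomial of $\Lambda$, so no corrections arise from normal ordering, and the sum for $\delta\Lambda$ telescopes.
\end{proof}

\begin{lemma}\label{lem:gen}
For $n>0$, an $\cO$-submodule $M'\subseteq M_n$ which contains all $J_{-k}M_{n-k}$, $k>0$, and is stable under $H_0$, is equal to $M_n$.
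\end{lemma}
\begin{proof}
We show by induction on $j$ that $U_{j,-r}w\in M'$ for all $r>0$ and $w\in M_{n-r}$. The case $j=1$ is the hypothesis.

By Lemma \ref{lem:lax}, $\delta U_j+2U_{j+1}'$ is a combination of $U_j''$ and fields $\no{(\partial^aJ)U_b}$ with $b\leq j$. By \eqref{modes}, the mode $-r$ of such a field sends $w$ into the span of vectors $U_{b,-l}\tilde w$ with $1\le b\leq j$ and $l>0$, hence into $M'$. Also, $\kappa(\delta U_j)_{-r}w=H_0U_{j,-r}w-U_{j,-r}H_0w$ lies in $M'$. Therefore $2rU_{j+1,-r}w\in M'$.
\end{proof}

\section{Local integrals of motion}
Classes $X,Y\in\cW/\partial\cW$ are said to commute if $X_{(0)}Y\in\partial\cW$. In this case their zero modes commute on every module. Let $\pi_e$ be the Fock module of $\pi_N$ generated by a vector $e$ on which $(J_N)_{(0)}=-(J_1)_{(0)}=\theta$, the other charges being zero. A field $X$ commutes with the affine screening operator if $X_{(0)}e\in\partial\pi_e$.

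\begin{thm}[\cite{FF}]\label{thm:FF}
For generic $\theta$, the classes of weight $s+1$ in $\cW(\gsl_N)/\partial\cW(\gsl_N)$ which commute with the affine screening operator form a space of dimension one if $N\nmid s$, and zero otherwise. All these classes commute with each other.
\end{thm}

Filter $\cV$ by giving $\partial^aU_k$ degree $k$. Then $\gr\cV$ is the algebra of differential polynomials in the symbols $u_k$ of the $U_k$. The operator $J_{(1)}$ acts on $\sum_ku_ku^{\nu-k}$ as an infinitesimal translation of $u$. Hence the symbols $\tilde u_k$ of the $\tilde U_k$ are given by
$$\lambda(u)=\sum_{k\geq0}u_k(u-u_1/\nu)^{\nu-k}=u^\nu+\sum_{k\geq2}\tilde u_ku^{\nu-k}.$$
On $\cW$ we have $\kappa^{-1}(\tilde U_3)_{(0)}=\pr\circ\,\delta$. By Lemma \ref{lem:lax}, this raises degree by at most one, and it induces the derivation $\bar\delta$ of $\gr\cW$ given by
\begin{equation}\label{benney}
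\bar\delta\lambda=-2u\,\lambda'+\tfrac2\nu\,\tilde u_2'\,\partial_u\lambda.
\end{equation}

\begin{lemma}\label{lem:unique}
Fix any $\kappa,\nu\neq0$. A class of weight $s+1$ in $\cW/\partial\cW$ which commutes with $\tilde U_3$, and in which $\tilde U_{s+1}$ has coefficient zero, is zero.
\end{lemma}
\begin{proof}
Choose a representative of minimal degree, and let $X$ be its symbol. If the class is nonzero, then $X\notin\partial\gr\cW$. Since $\partial$ is injective in positive weight, $\bar\delta X\in\partial\gr\cW$. Let $X_l$ be the component of $X$ of lowest polynomial degree $l$ which is not a total derivative. The hypothesis on $\tilde U_{s+1}$ gives $l\geq2$. By \eqref{benney}, the derivation $\tilde u_k\mapsto\tilde u_{k+1}'$ sends $X_l$ to a total derivative.

Following the symbolic method of Gelfand and Dickey, we identify polynomials of degree $l$ with symmetric polynomials in $l$ pairs $(\xi_i,t_i)$, via $\partial^a\tilde u_k\mapsto\xi^at^{k-2}$. Then $\partial$ is multiplication by $\sum\xi_i$, and the above derivation is multiplication by $\sum\xi_it_i$. These are coprime for $l\geq2$. So $\sum\xi_i$ divides $X_l$, which is a contradiction.
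\end{proof}

\begin{thm}\label{thm:IM}
For each $s\geq1$ there is a unique class $I_s=\tilde U_{s+1}+\cdots$ of weight $s+1$ in $\cW/\partial\cW$, defined over $\C[\kappa^{\pm1},\nu^{\pm1}]$, which commutes with $I_2=\tilde U_3$. The $I_s$ commute with each other. For every $\nu=N\geq2$ and generic $\theta$, their images span the integrals of Theorem \ref{thm:FF}.
\end{thm}
\begin{proof}
The condition on $I_s$ is a finite inhomogeneous linear system. By Lemma \ref{lem:unique}, its homogeneous part is injective at every point. By Theorem \ref{thm:FF} and the same lemma, it is solvable for $\nu=N\geq s+3$ and generic $\theta$. These points are dense, so there is a unique solution with regular coefficients. Commutativity holds on a dense set, hence everywhere.

For small $N$, we use the homomorphism $\cV_\nu\to\pi_1\otimes\cV_{\nu-2}\otimes\pi_1$ given by $\Lambda\mapsto(\partial+J_1)\Lambda(\partial+J_N)$, where $J_1,J_N$ generate the outer factors. It exists because it does for large integers $\nu$. Since $e$ is charged only under $J_1$ and $J_N$, the condition that $(I_s)_{(0)}e$ is a total derivative makes sense for all $\nu$. It is closed, because $\partial$ is injective on this module at every point. It holds for large integers $\nu$, so it holds for all $\nu=N\geq2$.

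It remains to see that the image of $I_s$ is nonzero if $N\nmid s$. By \eqref{benney}, $\bar\delta$ sends the coefficient of $u^{-1}$ in $\frac\nu s\lambda^{s/\nu}$ to a total derivative. By the proof of Lemma \ref{lem:unique}, this coefficient is the symbol of $I_s$. Write $s+1=jN+k$ with $2\leq k\leq N$. At $\nu=N$ the monomial $\tilde u_k\tilde u_N^j$ occurs in this symbol, because $s/N\notin\mathbb Z$.
\end{proof}

We also write $I_s$ for the zero mode. By \eqref{modes}, $E_s$ is the sum of $P_{s+1}$ and a polynomial in $P_2,\dots,P_s$. By \eqref{PQ},
\begin{equation}\label{triangular}
E_s(\psi_Q)=-\kappa s\sum_jx_j^{s-1}+(\text{a polynomial over $\cO$ in lower power sums}).
\end{equation}
So the coefficients of $Q$ are polynomials over $\cO$ in $E_2(\psi_Q),\dots,E_{n+1}(\psi_Q)$.

On $M_n^\circ$ we have $I_1=E_1-\kappa n$. Since $H-\tilde U_3$ is a combination of $J\tilde U_2$, $\no{J^3}$ and total derivatives, and $J_0=0$, we also have
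\begin{equation}\label{HI}
H_0v\equiv I_2v\mod\sum_{k>0}J_{-k}M,\qquad v\in M^\circ.
\end{equation}
In particular, $E_2(\psi)=P_3$ and $E_2(\psi_Q)=P_3-2\kappa\sum_jx_j$.

\section{Bethe functionals}
Let $\omega(x)=1-\frac{\kappa}{x(x+1)}$, so that $\omega(x)/\omega(-x)=\varphi(x)$. We consider symmetric rational functions in any number of variables, each labelled by a rational function of one variable called its \emph{type}. For $f$ of type $\chi$ and $g$ of type $\psi$, define the shuffle product
\begin{equation}\label{shuffle}
(f*g)(x)=\sum_{S\sqcup T}f(x_S)\,g(x_T)\prod_{i\in S}\psi(x_i)\prod_{i\in S,\,j\in T}\omega(x_i-x_j),
\end{equation}
of type $\chi\psi$. The sum is over all splittings of the variables into sets of the appropriate sizes. This product is associative, and $\sigma f=(\sum_jx_j)f$ is a derivation. Brackets and braces denote commutators and anticommutators.

Let $e_l$ be the constant function $1$ of type $1$ in $l$ variables. Let $q_k$ be the shuffle polynomial in the $e_l$ which expresses the $k$th power sum through elementary symmetric functions. We call $f$ \emph{bounded} if $f(tx)$ has no pole at $t=\infty$ for generic $x$.

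\begin{lemma}\label{lem:fock}
The $e_l$ commute, and $[\sigma q_k,q_l]=-kl\,q_{k+l}$. Let $p\in\C^N$ be arbitrary, and let $E$ be the eigenvalue of $H_0$ on the highest weight vector $v_P$ of $F(p)$. There are linear maps $g$ from $F(p)_n$ to bounded functions of type $\psi$ in $n$ variables, with $g(v_P)=1$, such that for $k>0$,
\begin{align}
g(J_{-k}v)&=\kappa\,[q_k,g(v)],\label{gJ}\\
g(H_0v)&=(E-2\kappa\sigma)\,g(v)+\kappa\sum_{l>0}l\,\{q_l,g(J_lv)\}.\label{gH}
\end{align}
\end{lemma}
\begin{proof}
All formulas below are polynomial in $\theta$, so we may take $\theta$ irrational. We begin with $N=1$. Fix $m\geq1$, and put
$$z_i=e^{y_i},\quad w_{ij}=\frac{z_iz_j}{(z_i-z_j)^2},\quad C=\sum_{i=1}^m\partial_i^2-2\kappa\sum_{i<j}w_{ij},\quad \hat q_k=\sum_{i=1}^mz_i^{-k},$$
where $\partial_i=\partial/\partial y_i$. Let $R_i=\partial_i+J(y_i)$ and $R=R_1\cdots R_m$. The coefficient $\Phi(v)$ of $v_P$ in $Rv$ is a differential operator with coefficients rational in $z$. Since $[R,J_{-k}]=\kappa[\hat q_k,R]$, we have
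\begin{equation}\label{PhiJ}
\Phi(J_{-k}v)=\kappa[\hat q_k,\Phi(v)].
\end{equation}

Next, Lemma \ref{lem:lax} gives $\kappa^{-1}[H_0,R_i]=-[\partial_i^2,R_i]+\no{J'(y_i)R_i+R_iJ'(y_i)}$. Insert this in $R$, and move the creation modes of $J'(y_i)$ to the left and its annihilation modes to the right. The contraction of $J'(y_i)$ with $R_j$ is $\kappa\,\partial_iw_{ij}$. Since $\partial_iw_{ij}=-\partial_jw_{ij}$, the contractions within a pair $\{i,j\}$ replace $R_iR_j$ with
$$\kappa\{\partial_iw_{ij},R_i\}+\kappa\{\partial_jw_{ij},R_j\}=2\kappa[w_{ij},R_iR_j].$$
The creation modes do not contribute to $\Phi$, and the annihilation part of $\sum_iJ'(y_i)$ is $-\sum_{l>0}l\hat q_lJ_l$. We obtain
\begin{equation}\label{PhiH}
\Phi(H_0v)=E\,\Phi(v)+\kappa[C,\Phi(v)]+\kappa\sum_{l>0}l\,\{\hat q_l,\Phi(J_lv)\}.
\end{equation}

We now pass to eigenfunctions of $C$. For dominant $\mu\in\mathbb Z^m$, let $u_i=\mu_i+\theta(\frac{m+1}2-i)$. Let $f_u$ be the product of $\prod_{i<j}\sinh^\theta\frac{y_i-y_j}2$ and the Jack polynomial with label $\mu$ and parameter $1/\theta$, normalized to be $1$ at $z=(1,\dots,1)$. By \cite[Ch.~VI]{Mac}, we have $Cf_u=(\sum u_i^2)f_u$, together with the Pieri formula
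$$e_l(z^{-1})f_u=\sum_{|S|=l}a_S(u)f_{u-1_S},\qquad a_S(u)=\prod_{i\in S,\,j\notin S}\frac{u_i-u_j-\theta}{u_i-u_j}.$$
Here $e_l(z^{-1})$ is the elementary symmetric polynomial, and $1_S$ is the indicator vector of $S$.

In the region $|z_1|\gg\dots\gg|z_m|$, $f_u$ is up to scale the only eigenseries of $C$ with leading term $z^u$. The operator $\Phi(v_P)$ commutes with $C$ by \eqref{PhiH}, and its leading term there is $\prod_i(\partial_i+p)$. Hence $\Phi(v_P)f_u=\prod_iP(u_i)f_u$.

Consider operators $D$ of degree $-l$ acting by $Df_u=\sum_dD_d(u)f_{u-d}$, with $d\in\mathbb Z_{\geq0}^m$ and $D_d$ rational. Say that $D$ has \emph{symbol} $f$ of type $\psi$ if for all $S$ of size $l$,
$$D_{1_S}(u)=f(x_S)\,a_S(u)\prod_{i\in S}P(u_i-1)\prod_{j\notin S}P(u_j),\qquad x_i=u_i-\half.$$
Type $1$ corresponds to $P=1$. For $l\leq m$ the symbol is determined by $D$. The coefficient of $f_{u-1_U}$ in $D\tilde Df_u$ is $\sum_{S\sqcup T=U}D_{1_S}(u-1_T)\tilde D_{1_T}(u)$, and
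$$a_S(u-1_T)\,a_T(u)=a_{S\sqcup T}(u)\prod_{i\in S,\,j\in T}\omega(x_i-x_j).$$
So symbols multiply according to \eqref{shuffle}. Moreover, $[C,D]$ has symbol $-2\sigma f$.

The operators $e_l(z^{-1})$, $\hat q_k$ and $\Phi(v_P)$ have symbols $e_l$, $q_k$ and $1$. Taking $m$ large, we deduce that the $e_l$ commute, and the identity $[[C,\hat q_k],\hat q_l]=2kl\,\hat q_{k+l}$ gives the second assertion. By \eqref{PhiJ}, each $\Phi(v)$ has a symbol $g(v)$ independent of $m$. Equations \eqref{PhiJ} and \eqref{PhiH} become \eqref{gJ} and \eqref{gH}.

For $N>1$, split the bosons into a first and a second group, and set $g(v\otimes w)=g(v)*g(w)$. Then \eqref{gJ} is the Leibniz rule. By \eqref{Hfree},
$$H_0=H_0\otimes1+1\otimes H_0+\sum_{l>0}l\,(J_{-l}\otimes J_l-J_l\otimes J_{-l}).$$
So \eqref{gH} follows from the identities
$$\{q,a\}*b-a*[q,b]=\{q,a*b\}=a*\{q,b\}+[q,a]*b.$$
Finally, $g(v)$ is a combination of shuffle products of constants, and $\omega$ and all the types are bounded. Hence $g(v)$ is bounded.
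\end{proof}

We extend $g$ to the two-parameter family. Replace $\psi(x_j)$ in \eqref{shuffle} with an indeterminate $\psi_j$, which is permuted along with $x_j$. Let $\mathcal B_n$ be the space of symmetric elements of $\cO[x_j,\psi_j,(x_i-x_j)^{-1},(x_i-x_j+1)^{-1}]$, where $1\le i\ne j\leq n$. Then $\bigoplus_n\mathcal B_n$ is a bimodule over the shuffle algebra generated by the $q_k$ and $\sigma q_k$.

\begin{lemma}\label{lem:G}
There are unique $\cO$-linear maps $G:M_n\to\mathcal B_n$ which specialize to $g$ at all Fock points. They satisfy \eqref{gJ} and \eqref{gH} with $E=P_3$. At any point where $\psi$ is rational, the function $G^\psi(v)$ obtained by setting $\psi_j=\psi(x_j)$ vanishes for all $v$ in the radical of $M(P)$.
\end{lemma}
\begin{proof}
We use induction on $n$. Consider the set of $v\in M_n$ for which some element of $\mathcal B_n$ specializes to $g(v)$ at all Fock points. By Lemma \ref{lem:fock} it satisfies the hypotheses of Lemma \ref{lem:gen}, so it is all of $M_n$. Uniqueness, linearity and the two identities follow from Lemma \ref{lem:dense}.

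Now replace $x_j$ with $tx_j$ and $\psi_j$ with the series $\psi(tx_j)$, and expand $G(v)$ at $t=\infty$. The coefficients lie in $\cO\otimes\C(x)$. Those of positive powers of $t$ vanish at all Fock points, hence identically. So $G^\psi(v)$ is always bounded.

Suppose that $G^\psi$ kills the radical in degrees less than $n$, and let $v$ be in the radical and of degree $n$. Then \eqref{gH} gives
$$G^\psi(H_0^av)=\Big(P_3-2\kappa\sum_jx_j\Big)^aG^\psi(v).$$
This is bounded for all $a$, so $G^\psi(v)=0$.
\end{proof}

For nonresonant $x$, let $\ev_x$ be evaluation on $\mathcal B_n$ at $x$ and $\psi_j=\prod_{k\neq j}\varphi(x_k-x_j)$. We call $\beta_x=\ev_x\circ\,G$ the \emph{Bethe functional}. It is defined on $M(P)_n$ for every $P$, whether or not \eqref{bethe} holds.

\begin{lemma}\label{lem:beta}
The functional $\beta_x$ is nonzero, it kills $\sum_{k>0}J_{-k}M(P)_{n-k}$, and $\beta_x\circ I_2=E_2(\psi_Q)\beta_x$. If $\psi$ is rational and $x$ is an admissible solution of \eqref{bethe}, then $\beta_x$ kills the radical.
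\end{lemma}
\begin{proof}
Since $\varphi(x)\varphi(-x)=1$, under $\ev_x$ we have $\prod_{i\in S}\psi_i=\prod_{i\in S,\,j\notin S}\varphi(x_j-x_i)$. Comparing terms in \eqref{shuffle} gives
\begin{equation}\label{trace}
\ev_x(f*b)=\ev_x(b*f)\qquad\text{for $f$ of type $1$}.
\end{equation}
By \eqref{gJ}, $\beta_x$ kills the image of each $J_{-k}$. The eigenvalue of $I_2$ follows from \eqref{HI} and \eqref{gH}. For an admissible solution, $\beta_x(v)$ is the value of $G^\psi(v)$ at $x$, so the last assertion follows from Lemma \ref{lem:G}.

To see that $\beta_x\neq0$, let $T_k=[H_0,J_{-k}]/(2\kappa^2)$. From \eqref{gJ}, \eqref{gH} and $[J_k,J_{-k}]=\nu\kappa k$, we get
$$G(T_kv)=-[\sigma q_k,G(v)]+\half\nu k^2\{q_k,G(v)\}.$$
For a polynomial $f$ in the $q_l$ of the appropriate degree, \eqref{trace} then yields
$$\ev_x\big(f*G(T_kv)\big)=\ev_x\big((\nu k^2q_k*f+[\sigma q_k,f])*G(v)\big).$$
By Lemma \ref{lem:fock}, $[\sigma q_k,\cdot\,]$ preserves the number of factors $q_l$ in a monomial. Hence $\beta_x(T_{k_1}\cdots T_{k_l}v_P)=\ev_x(f*1)$, where $f$ is a nonzero multiple of $q_{k_1}*\dots*q_{k_l}$ plus monomials with fewer factors. Some linear combination of these $f$ equals $e_n$, and $\ev_x(e_n*1)=\ev_x(1*e_n)=1$.
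\end{proof}

\section{Coincidences}
In this section we find the eigenvalue of every $I_s$ on $\beta_x$. We do so at a dense set of Fock points where it coincides with a highest weight eigenvalue.

\begin{thm}\label{thm:eigen}
For all parameters, all nonresonant $x$, and all $s\geq1$, we have $\beta_x\circ I_s=E_s(\psi_Q)\,\beta_x$ on $M(P)_n$.
\end{thm}
\begin{proof}
On a fixed vector of $M_n$, this is an identity between regular functions of $\theta,\nu,x$ and finitely many $P_k$. It therefore suffices to prove it for each $\theta$ and each large integer $\nu=N$, when
\begin{equation}\label{pinch}
P(u)=R(u)\prod_{j=1}^n\big((u-x_j)^2-\tfrac14\big),
\end{equation}
with $x$ and the monic polynomial $R$ generic subject to $P_1=0$. Let $M_N(P)$ be the Verma module of $\cW(\gl_N)$. It is isomorphic to $F(p)$ for generic $p$. Hence the $I_s$ have the same joint spectrum on $M_N(P)_n^\circ$ and $F(p)_n^\circ$, with multiplicities, for all $p$.

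\emph{Step 1: $\beta_x$ factors through $M_N(P)$.} For fixed $x$, consider the affine space of monic polynomials of degree $N$ satisfying $P_1=0$ and
$$P(x_j+\half)\prod_{k\neq j}\varphi(x_j-x_k)=P(x_j-\half),\qquad 1\leq j\leq n.$$
It contains \eqref{pinch}. On a dense open subset of it, all $P(x_j\pm\frac12)$ are nonzero, so $x$ is an admissible solution. There, by Lemma \ref{lem:beta}, $\beta_x$ kills $a_kv$ for all $v\in M$ and all $a$ in the kernel of $\cV_N\to\cW(\gl_N)$. This condition is polynomial in $P$, so it holds on the whole affine space.

\emph{Step 2: $(E_s(\psi_Q))_s$ is a joint eigenvalue on $F(p)_n^\circ$.} The Fock module of $\cW(\gl_2)$ with highest weight $(u-x)^2-\rho^2$ is a Heisenberg module tensored with a Virasoro Fock module of lowest weight $\Delta=(\rho^2-\frac14)/\kappa$. For $\Delta=0$, the Virasoro Fock module is nonzero in degree one, but the simple module is not. So there is a composition factor with $\Delta=1$, whose highest weight is $(u-x)^2-\frac14-\kappa$.

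Factoring $\Lambda$ embeds $\cW(\gl_N)$ in $\cW(\gl_2)^{\otimes n}\otimes\pi_{N-2n}$. By \eqref{PQ} and \eqref{pinch}, $F(p)$ then has a subquotient with a highest weight vector of weight $P_Q$. The eigenvalue $E_1-\kappa n$ of $I_1$ shows that the corresponding joint eigenvalue occurs in $F(p)_n^\circ$.

\emph{Step 3: the eigenvalue $P_3-2\kappa\sum_jx_j$ of $I_2$ on $F(p)_n^\circ$ has algebraic multiplicity one.} This is an open condition on $(x,R)$, so one example suffices. By \eqref{Hfree},
$$H_0=P_3+2\sum_ap_a\sum_{k>0}J_{a,-k}J_{a,k}+(\text{an operator independent of }p).$$
By \eqref{HI}, $I_2$ is the compression of $H_0$ to the Fock space of the $N-1$ bosons orthogonal to $J$. The compression of $\mathrm{diag}(-p_a)$ to $(1,\dots,1)^\perp$ has characteristic polynomial $N^{-1}dP/du$.

Take $x_j=t\xi_j$ and the roots of $R$ equal to $t\eta_i$. As $t\to\infty$, the eigenvalues of $(P_3-I_2)/(2\kappa t)$ tend to the sums $\sum_\zeta|\mu^\zeta|\,\zeta$. Here $\zeta$ runs over the $N-1$ critical points of $\prod_j(u-\xi_j)^2\prod_i(u-\eta_i)$, and $(\mu^\zeta)$ runs over tuples of partitions of total size $n$.

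Choose the $\xi_j$ real and linearly independent over $\mathbb Q$, and the $\eta_i$ in the upper half plane. A common translation achieves $P_1=0$ and shifts all these sums equally, so we may ignore it. Each $\xi_j$ is a simple critical point, and by the Gauss--Lucas argument all other critical points lie in the open upper half plane. Hence the value $\sum_j\xi_j$ occurs exactly once. This gives an example for large $t$.

By Step 1 and Lemma \ref{lem:beta}, $\beta_x$ is an eigenfunctional of $I_2$ on $M_N(P)^\circ_n$ for the simple eigenvalue of Step 3. It is therefore an eigenfunctional of every $I_s$, and its joint eigenvalue must be the one found in Step 2.
\end{proof}

\begin{cor}\label{cor:admissible}
Let $\psi$ be rational. For every admissible solution of \eqref{bethe}, there is a nonzero vector in $L(\psi)_n$ on which $I_s=E_s(\psi_Q)$ for all $s$. Distinct solutions give distinct joint eigenvalues, so there are at most $\dim L(\psi)_n$ of them.
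\end{cor}
\begin{proof}
By Lemma \ref{lem:beta} and Theorem \ref{thm:eigen}, $\beta_x$ is a nonzero joint eigenfunctional on $L(\psi)_n$. This space is finite-dimensional by Lemma \ref{lem:dim}, so it contains an eigenvector with the same eigenvalues. These determine $Q$ by \eqref{triangular}.
\end{proof}

\section{Completeness}
We now construct enough solutions for small $\theta$, by a version of Bethe's string ansatz. Fix $n$, and let
$$\Psi_r(z)=\psi(z)\psi(z+1)\cdots\psi(z+r-1).$$
A \emph{string} is a pair $(r,z)$ with $1\leq r\leq n$ and $\Psi_r(z)=1$. In either case of Lemma \ref{lem:dim}, consider the following conditions on $\psi$.
\begin{enumerate}
\item[(S1)] For each $r\leq n$, the function $\Psi_r-1$ has $N_r$ zeros in $\C$, all simple.
\item[(S2)] For each string, none of $z,\dots,z+r-1$ is a zero or pole of $\psi$.
\item[(S3)] For distinct strings $(r,z)$ and $(\tilde r,\tilde z)$, the difference $z-\tilde z$ is not an integer of absolute value at most $n$.
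\end{enumerate}

\begin{lemma}\label{lem:strings}
If {\rm (S1)--(S3)} hold, then for all small $\theta\neq0$, the equations \eqref{bethe} have at least $d_n$ admissible solutions.
\end{lemma}
\begin{proof}
By (S1), there are $d_n$ multisets of strings $(r_\alpha,z_\alpha)$ with $\sum_\alpha r_\alpha=n$. Fix one of them. Write $\theta=\epsilon^2$, and look for roots $x_{\alpha,1},\dots,x_{\alpha,r_\alpha}$ of the form
$$x_{\alpha,1}=z_\alpha+\epsilon\,\xi_\alpha,\qquad x_{\alpha,i+1}=x_{\alpha,i}+1+\epsilon^2b_{\alpha,i}.$$
For each $\alpha$ and $i$, multiply together the Bethe equations for $x_{\alpha,1},\dots,x_{\alpha,i}$. This gives an equivalent system, in which the factors $\varphi$ among these $i$ roots cancel. Note that
\begin{equation}\label{phi}
\varphi(x)=\frac{x+\theta}{x-\theta}\cdot\frac{x-1}{x-1+\theta}\cdot\frac{x+1-\theta}{x+1}.
\end{equation}
By (S3), factors between different strings are $1+O(\epsilon^2)$. Factors between two copies of the same string are $1+O(\epsilon)$, provided that their values of $\xi$ differ. So for $i<r_\alpha$ the equation is holomorphic at $\epsilon=0$, where it reads
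$$\Psi_i(z_\alpha)\,\frac{b_{\alpha,i}+1}{b_{\alpha,i}}=1.$$
By (S2) and (S3), $\Psi_i(z_\alpha)\neq0,1,\infty$. So there is a unique solution $b_{\alpha,i}$. It is nondegenerate and differs from $0$ and $-1$.

For $i=r=r_\alpha$, take the logarithm and divide by $\epsilon$. Another copy $\gamma$ of the same string gives $r$ differences of roots near $0$, and $r-1$ differences near each of $\pm1$. By \eqref{phi}, it contributes $(2r-2(r-1))/(\xi_\alpha-\xi_\gamma)+O(\epsilon)$. The equation is again holomorphic at $\epsilon=0$, where it reads
$$\frac{d\Psi_r}{dz}(z_\alpha)\,\xi_\alpha+\sum_{\gamma}\frac2{\xi_\alpha-\xi_\gamma}=0.$$
The sum is over the other copies of the string, and the derivative is nonzero by (S1). After rescaling, this is the Stieltjes system $\xi_\alpha=\sum_\gamma(\xi_\alpha-\xi_\gamma)^{-1}$. It is solved by the zeros of a Hermite polynomial, where its Jacobian is the identity plus a positive semidefinite matrix.

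The implicit function theorem gives a solution for small $\epsilon\ne0$. It is admissible by (S2) and (S3), since $b_{\alpha,i}\neq0,-1$ and $\xi_\alpha\neq\xi_\gamma$. By (S3), different multisets of strings give solutions with different limits.
\end{proof}

\begin{lemma}\label{lem:generic}
If $N\geq3$, conditions {\rm (S1)--(S3)} hold for generic $\psi$ in each case of Lemma \ref{lem:dim}.
\end{lemma}
\begin{proof}
The function $\Psi_r-1$ has at most $N_r$ zeros in $\C$, so the conditions are Zariski open. They are also invariant under translation. It suffices to give one example in each case.

In case (a), take $P(u)=t^Nf(u/t)$, with $f$ generic and $t$ large. We have $\Psi_r(z)=P(z+r-\frac12)/P(z-\frac12)$. For each $r$ and each of the $N-1$ critical points $\zeta$ of $f$, there is a string with
$$z+\frac{r-1}2=t\zeta-\frac{r^2f'''(\zeta)}{24\,t\,f''(\zeta)}+O(t^{-3}).$$
Since $N\geq3$, we may assume that $f,f'',f'''$ are nonzero at each $\zeta$. All three conditions follow.

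In case (b), start from this $P=\prod_a(u+p_a)$, and take
$$\psi=\prod_a\frac{u+p_a+\frac12+\epsilon}{u+p_a-\frac12}$$
with $\epsilon$ small. The strings above persist. In addition, for each $a$ and each $k,l\geq1$ with $k+l=r$, there is a string with
$$z=-p_a+\half-l+\frac{\epsilon\,\rho}{1-\rho}+O(\epsilon^2),\qquad \rho=\frac{P(-p_a+k)}{P(-p_a-l)}.$$
Here $\rho=-\frac kl\big(1+\gamma_a(k+l)t^{-1}+O(t^{-2})\big)$, with $\gamma_a\neq0$ for generic $f$. For fixed $a$, these numbers are distinct and differ from $0$ and $1$. We have found $N-1+N(r-1)=N_r$ strings of length $r$, and they satisfy (S2) and (S3).
\end{proof}

\begin{thm}\label{thm:complete}
Let $N\geq3$ and $n\geq0$. In each case of Lemma \ref{lem:dim}, there is a dense Zariski open set of pairs $(\theta,\psi)$ on which \eqref{bethe} has exactly $d_n$ admissible solutions, and the corresponding eigenvectors form a basis of $L(\psi)_n$ with distinct joint eigenvalues. In case (a), $L(\psi)_n$ is then the degree $n$ subspace of the Verma module of $\cW(\gsl_N)$.
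\end{thm}
\begin{proof}
The set of pairs with at least $d_n$ admissible solutions is constructible. It is Zariski dense by Lemmas \ref{lem:strings} and \ref{lem:generic}, so it contains a dense open set. On this set, Corollary \ref{cor:admissible} gives $d_n$ eigenvectors with distinct joint eigenvalues. By Lemma \ref{lem:dim} they form a basis, and there are no further admissible solutions.
\end{proof}

Finally, we specialize to arbitrary parameters.

\begin{thm}\label{thm:Q}
Let $\theta\neq0,1$ and $\nu\neq0$, and let $\psi=A/B$ be rational. There is a monic polynomial $\mathbf Q(u)$ of degree $n$, whose coefficients are polynomials in $I_2,\dots,I_{n+1}$, such that on $L(\psi)_n$ we have $I_s=E_s(\psi_{\mathbf Q})$ for all $s\geq1$, and $\mathbf Q$ satisfies \eqref{baxter}. In particular, every joint eigenvalue is $(E_s(\psi_Q))_{s\geq1}$ for a unique monic $Q$ of degree $n$, and this $Q$ satisfies \eqref{baxter}.
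\end{thm}
\begin{proof}
By \eqref{triangular}, the equations $I_s=E_s(\psi_{\mathbf Q})$ for $2\leq s\leq n+1$ define $\mathbf Q$ on $M_n^\circ$ over $\cO$. Consider the operators $I_s-E_s(\psi_{\mathbf Q})$ for all $s$, together with the coefficients of the remainder in the division \eqref{baxter}. The condition that these send $M_n^\circ$ into the radical is closed.

Fix $N\geq3$, and let $(\theta,A,B)$ vary with $\deg A=\deg B=N$, allowing common factors. By Theorem \ref{thm:complete} the condition holds on a dense set, so it holds everywhere.

If $\deg A<3$, apply this to $DA$ and $DB$, where $D$ is a generic monic cubic. Let $\mathcal A$ be the algebra generated by the $I_s$ on $L(\psi)_n$. The algebra $\mathcal A[u]/(\mathbf Q)$ is finite-dimensional, so $D$ is invertible in it and can be cancelled.
\end{proof}

We conclude with the Virasoro algebra. Here $c=1-6/\kappa$, $P=u^2-p^2$, and the lowest weight is $\Delta=(p^2-\frac14)/\kappa$. The image of $I_2$ is zero, so $\sum_jx_j=0$. The symbol found in the proof of Theorem \ref{thm:IM} shows that $I_3$ maps to $\frac{\kappa^2}4(\no{TT})_0$, where $T$ is the Virasoro field. On a highest weight vector, $(\no{TT})_0$ acts by
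$$f(\Delta)=\Delta^2-\frac{c+2}{12}\Delta+\frac{c(5c+22)}{2880};$$
see \cite{BLZI}. Expanding \eqref{PQ}, we find that its eigenvalues in degree $n$ are
$$f(\Delta+n)+4n\Delta+2n(n-1)-\frac{12}\kappa\sum_jx_j^2.$$
For $n=2$ the roots are $\pm t/2$, where $2t^4-(\kappa+2)t^2-4\kappa^2\Delta=0$. This agrees with the matrix of $(\no{TT})_0$ given in \cite{KP}.

For $N=2$ all strings are centered at the origin, so (S3) fails when $n\geq3$. This is why Theorem \ref{thm:complete} requires $N\geq3$, while Corollary \ref{cor:admissible} and Theorem \ref{thm:Q} do not.

\begin{thebibliography}{FJMMII}

\bibitem[AO]{AO} M. Aganagic and A. Okounkov, \textit{Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. 17 (2017), 565--600.

\bibitem[AL]{AL} M. Alfimov and A. Litvinov, \textit{On spectrum of ILW hierarchy in conformal field theory II: coset CFT's}, JHEP 02 (2015), 150.

\bibitem[Ar]{Ar} T. Arakawa, \textit{Representation theory of $\cW$-algebras}, Invent. Math. 169 (2007), 219--320.

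\bibitem[AM]{AM} T. Arakawa and A. Molev, \textit{Explicit generators in rectangular affine $\cW$-algebras of type $A$}, Lett. Math. Phys. 107 (2017), 47--59.

\bibitem[BLZI]{BLZI} V. Bazhanov, S. Lukyanov, and A. Zamolodchikov, \textit{Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}, Comm. Math. Phys. 177 (1996), 381--398.

\bibitem[BLZII]{BLZII} V. Bazhanov, S. Lukyanov, and A. Zamolodchikov, \textit{Higher-level eigenvalues of $Q$-operators and Schr\"odinger equation}, Adv. Theor. Math. Phys. 7 (2003), 711--725.

\bibitem[CKL]{CKL} T. Creutzig, V. Kovalchuk, and A. Linshaw, \textit{Generalized parafermions of orthogonal type}, J. Algebra 593 (2022), 178--192.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, \textit{Integrals of motion and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996, 349--418.

\bibitem[FJMMI]{FJMMI} B. Feigin, M. Jimbo, T. Miwa, and E. Mukhin, \textit{Quantum toroidal $\gl_1$ and Bethe ansatz}, J. Phys. A 48 (2015), 244001.

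\bibitem[FJMMII]{FJMMII} B. Feigin, M. Jimbo, T. Miwa, and E. Mukhin, \textit{Finite type modules and Bethe ansatz for quantum toroidal $\gl_1$}, Comm. Math. Phys. 356 (2017), 285--327.

\bibitem[FJM]{FJM} B. Feigin, M. Jimbo, and E. Mukhin, \textit{Integrals of motion from quantum toroidal algebras}, J. Phys. A 50 (2017), 464001.

\bibitem[FH]{FH} E. Frenkel and D. Hernandez, \textit{Baxter's relations and spectra of quantum integrable models}, Duke Math. J. 164 (2015), 2407--2460.

\bibitem[GR]{GR} D. Gaiotto and M. Rap\v{c}\'ak, \textit{Miura operators, degenerate fields and the M2-M5 intersection}, JHEP 01 (2022), 086.

\bibitem[GRZ]{GRZ} D. Gaiotto, M. Rap\v{c}\'ak, and Y. Zhou, \textit{Deformed double current algebras, matrix extended $\cW_\infty$ algebras, coproducts, and intertwiners from the M2-M5 intersection}, arXiv:2309.16929.

\bibitem[KP]{KP} M. Kudrna and T. Proch\'azka, \textit{On $\cW$-algebras and ODE/IM correspondence}, arXiv:2508.20793.

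\bibitem[Lin]{Lin} A. Linshaw, \textit{Universal two-parameter $\cW_\infty$-algebra and vertex algebras of type $\cW(2,3,\dots,N)$}, Compos. Math. 157 (2021), 12--82.

\bibitem[Lit]{Lit} A. Litvinov, \textit{On spectrum of ILW hierarchy in conformal field theory}, JHEP 11 (2013), 155.

\bibitem[LV]{LV} A. Litvinov and I. Vilkoviskiy, \textit{Liouville reflection operator, affine Yangian and Bethe ansatz}, JHEP 12 (2020), 100.

\bibitem[Mac]{Mac} I. G. Macdonald, \textit{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[MR]{MR} D. Masoero and G. Ruzza, \textit{ODE/IM correspondence at the free-fermion point. Laguerre Wronskians, shifted symmetric functions, and quantum KdV}, arXiv:2605.24563.

\bibitem[Pr]{Pr} T. Proch\'azka, \textit{Exploring $\cW_\infty$ in the quadratic basis}, JHEP 09 (2015), 116.

\bibitem[PR]{PR} T. Proch\'azka and M. Rap\v{c}\'ak, \textit{$\cW$-algebra modules, free fields, and Gukov--Witten defects}, JHEP 05 (2019), 159.

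\bibitem[PW]{PW} T. Proch\'azka and A. Watanabe, \textit{On Bethe equations of 2d conformal field theory}, arXiv:2301.05147.

\bibitem[SV]{SV} O. Schiffmann and E. Vasserot, \textit{Cherednik algebras, $\cW$-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. IH\'ES 118 (2013), 213--342.

\bibitem[Z]{Z} Y. Zhu, \textit{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996), 237--302.

\end{thebibliography}
\end{document}
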